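\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Curved Barriers and the\\Transcendental Yau--Tian--Donaldson Conjecture}
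\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The transcendental Yau--Tian--Donaldson conjecture is shown to be false. We construct K\"ahler classes on a toric threefold which contain no metric of constant scalar curvature, although they are K-polystable for all K\"ahler test configurations and for all piecewise linear functions with real coefficients. The proof reads K-semistability as a convex order and prescribes its irreducible components, in the sense of martingale transport, so that they meet along curved barriers. It follows that the set of classes containing a metric of constant scalar curvature need not be semialgebraic, and that destabilizing toric degenerations of a fixed manifold may require arbitrarily many components.
\end{abstract}

\section{Introduction}\label{se:intro}

Let $X$ be a compact complex manifold of dimension $n$ and let $\alpha$ be a K\"ahler class on $X$. A \emph{K\"ahler test configuration} for $(X,\alpha)$ consists of a normal compact K\"ahler space $\cX$ with a $\C^{*}$-action, a flat equivariant map $\cX\to\PP^{1}$, an equivariant isomorphism $\cX\setminus\cX_{0}\cong X\times(\PP^{1}\setminus\{0\})$, and a K\"ahler class $\cA$ which restricts to $\alpha$ on the nonzero fibers. Its Donaldson--Futaki invariant is
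\begin{equation}\label{eq:DF}
 \DF(\cX,\cA)=\frac{1}{\alpha^{n}}\Big(K_{\cX/\PP^{1}}\cdot\cA^{n}+\frac{A}{n+1}\,\cA^{n+1}\Big),\qquad A=\frac{n\,c_{1}(X)\cdot\alpha^{n-1}}{\alpha^{n}},
\end{equation}
computed on a resolution. Adding a multiple of the fiber to $\cA$ does not affect~\eqref{eq:DF}, so one may equally well work with relatively K\"ahler classes. The pair $(X,\alpha)$ is \emph{K-semistable} if $\DF\geq0$ for all test configurations. It is \emph{K-polystable} if, in addition, $\DF=0$ occurs only for products; that is, when the part of $\cX$ over $\C$ is $X\times\C$, with the action induced by a one-parameter group of automorphisms of $X$.

These notions are due to Dervan and Ross~\cite{DR} and Sj\"ostr\"om Dyrefelt~\cite{SD18,SD20}; see also~\cite{Dervan}. Writing cscK for ``constant scalar curvature K\"ahler,'' the transcendental form of the Yau--Tian--Donaldson conjecture is the equivalence
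\begin{equation}\label{eq:YTD}
 \alpha\mbox{ contains a cscK metric}\quad\Longleftrightarrow\quad (X,\alpha)\mbox{ is K-polystable.}
\end{equation}
Our purpose is to disprove~\eqref{eq:YTD} and to describe the wall in the K\"ahler cone along which it fails.

\subsection{Stability for Line Bundles}

In Donaldson's original conjecture~\cite{Don02}, both $\alpha$ and $\cA$ are rational. Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman~\cite{ACGT} found evidence against that formulation, and Liu~\cite{Liu} has recently disproved it by a projective bundle of dimension five. In both examples, the metric is obstructed by a function $(x-c)^{+}$ of a moment coordinate, and algebraic test configurations miss the obstruction because $c$ is irrational. However, such a function does define a K\"ahler test configuration, as Dervan~\cite[Example~2.15]{Dervan} observed for the first example. Hence neither example contradicts~\eqref{eq:YTD}, and one may ask whether rationality was the only defect of the original conjecture.

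In the positive direction, cscK metrics are now characterized by stronger conditions. Boucksom and Jonsson~\cite{BouJon} complete the space of test configurations, Darvas and Zhang~\cite{DZ} use a quantitative variant of stability, and Trusiani~\cite{Tru1,Tru2} obtains the correspondence with uniform K-stability, for line bundles as well as for transcendental classes. These results do not decide whether the strict inequality in~\eqref{eq:YTD} is already sufficient.

\subsection{Stability and the Convex Order}

If $X$ is toric, the class $\alpha$ corresponds to a polytope $P\subseteq\R^{n}$ with a boundary measure $\sigma$. Following~\cite{Don02}, stability is governed by the values of
\begin{equation}\label{eq:L}
 L_{P}(f)=\int_{\partial P}f\,d\sigma-A\int_{P}f
\end{equation}
on convex functions $f$. The inequality $L_{P}\geq0$ says that $A$ times the Lebesgue measure on $P$ precedes $\sigma$ in the convex order. By Strassen's theorem~\cite{Strassen}, this means that a martingale transports the first measure to the second.

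Our starting point is the work of Beiglb\"ock, Nutz and Touzi~\cite{BNT} on martingale transport between measures $\mu\leq_{c}\nu$ on the line. There, barriers which no transport can cross cut the line into the irreducible components of~\cite{BeiJui}. The key observation of~\cite{BNT} is that $\int f\,d(\nu-\mu)$ controls a convex function $f$ up to \emph{one affine function per component}, while it gives no control at the barriers. Accordingly, they analyze each component separately and then assemble the results. In several dimensions the components are convex sets of varying dimension, and there may be uncountably many of them~\cite{DMT,GKL}. Decompositions of semistable polygons along straight lines appear in the work of Donaldson~\cite{Don02} and Sz\'ekelyhidi~\cite{Sze08}.

We apply this idea in reverse: we first choose the components and then build a polytope which has them. The basic pattern is formed by the sets on which
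$$
 \max\{|y|,\Theta(x)\}
$$
is affine, where $\Theta$ is a positive convex function that is strictly convex on one interval and affine on either side of it. There are four two-dimensional cells and a continuum of vertical segments, suspended between two curved barriers. A piecewise linear convex function which respects this pattern must be affine. Theorem~\ref{th:null} realizes two copies of the pattern in a Delzant polytope. As a result, $L_{P}$ vanishes on a non-affine convex function but is positive on every non-affine piecewise linear one, whatever its coefficients.

To disprove~\eqref{eq:YTD}, we must also treat test configurations without torus symmetry. For this we use concave transforms and initial filtrations, as in~\cite{BC,CS,Sze15,WN}; the strategy of showing that $\DF=0$ forces the transforms to be affine and equal is also that of~\cite{Liu}. The additional ingredient is a lower bound for $\DF$ which penalizes non-integral slopes and passes to the limit in real classes (Lemma~\ref{le:DFbound}).

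The main result (Theorem~\ref{th:main}) provides a two-parameter family of K\"ahler classes on one threefold, divided by a wall. There are cscK metrics on one side, the other side is unstable, and every class on the wall violates~\eqref{eq:YTD}. The equation of the wall contains a logarithm, so the cscK classes do not form a semialgebraic set (Corollary~\ref{co:semialg}). Near the wall, there are unstable line bundles which pass all toric tests with any prescribed number of components (Corollary~\ref{co:complexity}). This limits what can be expected from effective stability criteria such as those discussed in~\cite{Delcroix}.

Section~\ref{se:prelim} collects the facts we need about toric manifolds. The polytopes are constructed in Section~\ref{se:construction} and their components are analyzed in Section~\ref{se:components}. Section~\ref{se:testconf} passes from convex functions to general test configurations, and Section~\ref{se:main} contains the main results.

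\section{Preliminaries on Toric Manifolds}\label{se:prelim}

Let $P=\bigcap_{i}\{\ell_{i}\geq0\}\subseteq\R^{n}$ be a polytope with the origin in its interior and with facets $\{\ell_{i}=0\}$, where $\ell_{i}=\langle n_{i},\cdot\rangle+c_{i}$ with $n_{i}\in\Z^{n}$ primitive and $c_{i}\in\R$. It is \emph{Delzant} if the normals $n_{i}$ at each vertex form a basis of $\Z^{n}$. Then its normal fan defines a smooth projective toric manifold $X$, with toric divisors $Z_{i}$, and $\alpha_{P}=\sum c_{i}[Z_{i}]$ is a K\"ahler class. On the $i$-th facet, $\sigma$ is the surface measure divided by $|n_{i}|$. We have $\alpha_{P}^{n}=n!|P|$ and $A=\sigma(\partial P)/|P|$, and the Futaki invariant is zero if and only if $L_{P}$ vanishes on affine functions. We write $P_{j}\to P$ if the polytopes have the same normal fan and the numbers $c_{i}$ converge.

Let $\cC(P)$ be the set of lower semicontinuous convex functions $f:P\to(-\infty,\infty]$ which are $\sigma$-integrable. They are finite in the interior and integrable on $P$. We call $f$ \emph{normalized} if $f\geq f(0)=0$, and \emph{locally piecewise linear} if every interior point has a neighborhood on which $f$ is a maximum of finitely many affine functions with real coefficients.

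The following criterion is known. Necessity is~\cite[Theorem~4.6]{CLS}, and sufficiency combines~\cite{Don02,ZZ} with the existence theorem of Chen and Cheng~\cite{CC}; see~\cite{Apostolov} for an account covering all K\"ahler classes.

\begin{proposition}\label{pr:criterion}
 The class $\alpha_{P}$ contains a cscK metric if and only if $L_{P}$ vanishes on affine functions and there is $\eps>0$ such that $L_{P}(f)\geq\eps\int_{\partial P}f\,d\sigma$ for all normalized continuous convex functions $f$ on $P$.
\end{proposition}

We shall also use Donaldson's compactness argument~\cite{Don02}, with a varying polytope.

\begin{lemma}\label{le:compact}
 Let $P_{j}\to P$ and let $f_{j}\in\cC(P_{j})$ be normalized with $\sup_{j}\int_{\partial P_{j}}f_{j}\,d\sigma<\infty$. Along a subsequence, $f_{j}$ converges locally uniformly in the interior of $P$ to a normalized $f\in\cC(P)$, and
 $$
  \int_{P_{j}}f_{j}\to\int_{P}f,\qquad L_{P}(f)\leq\liminf L_{P_{j}}(f_{j}).
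 $$
 If $\int_{\partial P_{j}}f_{j}\,d\sigma=1$ and $\limsup L_{P_{j}}(f_{j})\leq0$, then $f$ is not affine.
\end{lemma}

\begin{proof}
 A normalized function is nondecreasing along rays from the origin. Hence there is a constant $C$ such that $\int_{P_{j}\setminus aP_{j}}f_{j}\leq C(1-a)$ for $0\leq a<1$. In particular, the $f_{j}$ are bounded in $L^{1}$, so that a subsequence converges locally uniformly, and the same estimate gives the convergence of the integrals. Extend the limit $f$ to $\partial P$ by radial limits. For $a<1$,
 $$
  \int_{\partial P}f(a\,\cdot)\,d\sigma=\lim\int_{\partial P_{j}}f_{j}(a\,\cdot)\,d\sigma\leq\liminf\int_{\partial P_{j}}f_{j}\,d\sigma,
 $$
 and we let $a\uparrow1$. Under the last hypothesis, $A\int_{P}f\geq1$, whereas the only normalized affine function is zero.
\end{proof}

\section{A Family of Polytopes}\label{se:construction}

We write the points of $\R^{3}$ as $(p,z)$ with $p=(x,y)$. Our polytopes will have the form
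\begin{equation}\label{eq:form}
 P=\{(p,z):\,p\in\Delta,\ -h_{-}(p)\leq z\leq h_{+}(p)\},
\end{equation}
where $\Delta$ is a rectangle centered at the origin with sides parallel to the axes. We first partition $\Delta$, then define $h_{\pm}$, and finally adjust the polytope to the partition.

\subsection{The Cells}

A \emph{configuration} consists of such a rectangle $\Delta$, a convex function $\theta\in C^{1}[2,5]$ and a number $s$. We only consider configurations close to the reference configuration
$$
 \Delta^{0}=[-20,20]\times[-2,2],\qquad\theta\equiv1,\qquad s=4,
$$
where closeness of $\theta$ refers to the $C^{1}$ norm. Objects belonging to the reference configuration carry the superscript $0$.

Let $\Theta:\R\to(0,\infty)$ be the convex function which equals $\theta$ on $[3,s]$, has slope $-1$ on $(-\infty,3)$, and has slope $1/10$ on $(s,\infty)$. Define the following subsets of $\Delta$:
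\begin{align*}
 K_{0}&=\{|x|\leq3,\ |y|\leq\Theta(|x|)\}, & K_{\pm}&=\{\pm y\geq\Theta(x)\},\\
 K_{1}&=\{x\geq s,\ |y|\leq\Theta(x)\}, & B&=\{3\leq x\leq s,\ |y|\leq\theta(x)\}.
\end{align*}
The seven convex sets $K_{0}$, $K_{1}$, $K_{+}$, $K_{-}$, $-K_{1}$, $-K_{+}$, $-K_{-}$ are the \emph{cells}. Together with the two \emph{bridges} $B$ and $-B$, they cover $\Delta$ and have disjoint interiors. We also need the extended bridges
$$
 W=\{2\leq|x|\leq5,\ |y|\leq\theta(|x|)\}.
$$
As $\theta<\Theta$ on $[2,3)\cup(s,5]$, every vertical section of $W$ lies in one of $K_{0}$, $\pm B$, $\pm K_{1}$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.9]
 \draw (0,2)--(10,2)--(10,-2)--(0,-2);
 \draw[dashed] (0,-2)--(0,2);
 \foreach \e in {1,-1}{
  \draw[thick] (2,2*\e)--(3,\e);
  \draw[thick,domain=3:5] plot (\x,{\e*(0.6+0.1*(5-\x)*(5-\x))});
  \draw[thick] (5,0.6*\e)--(8.5,2*\e);}
 \foreach \a in {3,3.2,3.4,3.6,3.8,4,4.2,4.4,4.6,4.8,5}
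  \draw (\a,{0.6+0.1*(5-\a)*(5-\a)})--(\a,{-0.6-0.1*(5-\a)*(5-\a)});
 \node at (1.4,0) {$K_{0}$}; \node at (8,0) {$K_{1}$};
 \node at (4.8,1.45) {$K_{+}$}; \node at (4.8,-1.45) {$K_{-}$};
 \node[fill=white,inner sep=2pt] at (4,0) {$B$};
\end{tikzpicture}
\caption{The right half of $\Delta$, not to scale.}
\end{figure}

For a cell $K$, let $o_{K}$ be the barycenter of $K^{0}\setminus W^{0}$. Direct integration gives
$$
 o_{K_{0}}=0,\qquad o_{K_{\pm}}=(\tfrac{83}{13},\pm\tfrac{64}{39}),\qquad o_{K_{1}}=(a_{1},0)\quad\mbox{with }13<a_{1}<13.5.
$$
Set $r=10^{-7}$ and $U(x,y)=U_{1}(x)+U_{2}(y)$, where
\begin{align*}
 U_{1}(x)&=\sum_{a}(|x|-a)^{+},&& a\in\{r,\,2,\,5,\,\tfrac{83}{13}\pm r,\,a_{1}\pm r\},\\
 U_{2}(y)&=\sum_{a}(|y|-a)^{+},&& a\in\{r,\,\tfrac{64}{39}\pm r\}.
\end{align*}
The creases of $U$ are $14$ vertical and $6$ horizontal lines, which meet in $84$ \emph{grid points}. Each grid point is interior to a cell, and the four points $o_{K}+(\pm r,\pm r)$ are grid points for every cell $K$.

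\begin{lemma}\label{le:weights}
 There are $\eps_{0}>0$ and weights $\omega_{v}=\omega_{-v}>0$, indexed by the grid points, with the following properties for every cell $K$. First,
 \begin{equation}\label{eq:weights}
  \sum_{v\in K}\omega_{v}\,(1,v)=\int_{K^{0}\setminus W^{0}}(1,p)\,dp.
 \end{equation}
 Second, let the configuration be sufficiently close to the reference one, let $\phi\geq0$ be convex on $K$ with $\phi(o_{K})=0$, and set $I=\int_{K\setminus W}\phi$. Then
 \begin{equation}\label{eq:small}
  \sup_{|p-o_{K}|\leq2r}\phi(p)\leq I,\qquad \sum_{v\in K}\omega_{v}\sup_{|p-v|\leq\eps_{0}}\phi(p)\leq\frac{I}{20}.
 \end{equation}
\end{lemma}

\begin{proof}
 The disc of radius $1/5$ around $o_{K}$ lies in $K\setminus W$. The value of $\phi$ at the center of a disc is at most its mean over that disc, so $\phi\leq32I$ within distance $1/10$ of $o_{K}$. As $\phi(o_{K})=0$, it follows that $\phi\leq640rI$ within distance $2r$. Moreover, every grid point in $K$ lies on a segment whose endpoints are interior to $K^{0}\setminus W^{0}$. Applying the mean value inequality near these endpoints, we find $\eps_{0}\in(0,r/2)$ and $C$ such that $\phi\leq CI$ within distance $\eps_{0}$ of all grid points in $K$.

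 Assign a common weight $\kappa>0$ to the grid points which are not of the form $o_{K}+(\pm r,\pm r)$. For small $\kappa$, equation~\eqref{eq:weights} can be solved with positive, symmetric weights on the remaining points, because $o_{K}$ is interior to their square. These four weights add up to at most $|\Delta^{0}|=160$. Thus the sum in~\eqref{eq:small} is at most $(160\cdot640r+84\kappa C)I$, which is at most $I/20$ for small $\kappa$.
\end{proof}

\subsection{The Facets}

The weights are now fixed, and $\delta>0$ is a small parameter. Put
$$
 A=\delta^{2},\qquad H=(1-\delta)/\delta^{2},\qquad h_{0}=H-U,
$$
so that $1-Ah_{0}=\delta+\delta^{2}U$. At this stage $A$ is merely a constant; we shall arrange below that it equals $\sigma(\partial P)/|P|$. Our first step is to lower $h_{0}$ near the boundary so that the vertical facets become negligible.

\begin{lemma}\label{le:closing}
 For small $\eps>0$, there are a rectangle $\Delta\supseteq\Delta^{0}$ within distance $\eps$ of $\Delta^{0}$ and an even, concave, piecewise linear function $h_{1}$ with slopes in $\Z^{2}$ such that
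 \begin{enumerate}
  \item $0<h_{1}\leq h_{0}$ on $\Delta$ and $h_{1}\leq\eps$ on $\partial\Delta$;
  \item $h_{1}=h_{0}$ on $\Delta'=\{p\in\Delta^{0}:\dist(p,\partial\Delta^{0})\geq\eps\}$;
  \item the polytope $\{p\in\Delta,\ |z|\leq h_{1}(p)\}$ satisfies the Delzant condition at all vertices except those over the grid points.
 \end{enumerate}
\end{lemma}

\begin{proof}
 For an integer $M>\max\{7,H/\eps\}$, let $h$ be the minimum on $\R^{2}$ of $h_{0}$ and the three functions
 $$
  \tfrac{\eps}{2}+M(20-|x|),\qquad\tfrac{\eps}{2}+M(2-|y|),\qquad\tfrac{\eps}{2}+M(22-|x|-|y|).
 $$
 Then $h=h_{0}$ near $\Delta'$. Outside the interior of $\Delta^{0}$, we have
 $$
  h=\tfrac{\eps}{2}-M(|x|-20)^{+}-M(|y|-2)^{+},
 $$
 so all vertices of the graph lie over $\Delta^{0}$. The superdifferentials of $h$ form a subdivision of $S=[-M,M]^{2}$ into lattice polygons. The grid points correspond to the unit squares tiling $S_{0}=[-7,7]\times[-3,3]$.

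 We refine this subdivision by pulling, as in~\cite{HPPS}. Let $m\in S\setminus S_{0}$ be a lattice point and $c=\sup(h-\langle m,\cdot\rangle)$. Replace $h$ by its minimum with the two functions $\pm\langle m,\cdot\rangle+c-\eps'$, where $\eps'>0$ is small. No polygon contains both $m$ and $-m$, since the origin is interior to $S_{0}$. The effect is therefore to replace each polygon containing $m$ by the triangles which join $m$ to its sides not containing $m$, and likewise for $-m$. The other polygons are unchanged. For small $\eps'$, the function is unchanged near $\Delta'$, and its new vertices are as close as we wish to old ones.

 Perform this operation successively for all pairs $\pm m$ and call the result $h_{1}$. Now every lattice point of $S$ is a vertex of the subdivision. Every polygon outside $S_{0}$ contains a lattice point outside $S_{0}$ and hence is a triangle. These triangles contain no further lattice points, so they are unimodular, which is the Delzant condition at the corresponding vertices.

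 Choose $\Delta$ slightly larger than $\Delta^{0}$, so that all vertices of the graph lie over its interior. If the numbers $\eps'$ were small enough, this can be done such that~(i) holds. The unbounded creases correspond to the unit segments of $\partial S$. They cross the sides of $\Delta$ perpendicularly, away from the corners, and the slope jumps by a unit vector across each of them. Thus the vertices over $\partial\Delta$ satisfy the Delzant condition as well.
\end{proof}

We take $\eps=\delta^{2}$ and cut the resulting polytope three times. Recall that an edge $\{\ell_{1}=\ell_{2}=0\}$ of a Delzant polytope is \emph{blown up with depth $b$} by imposing $\ell_{1}+\ell_{2}\geq b$. The result is Delzant if $\ell_{1}+\ell_{2}>b$ at all vertices off the edge.

\begin{enumerate}
 \item[(1)] \emph{Diamonds.} Near a grid point $v$, the function $U$ is the sum of $\frac12|p-v|_{1}$ and an affine function with slope in $(\frac12+\Z)^{2}$. On the top and on the bottom, we replace $|p-v|_{1}$ by $\max\{|p-v|_{1},b_{v}\}$. Here $b_{v}=b_{-v}$ is the small positive solution of
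 \begin{equation}\label{eq:mass}
  b_{v}^{2}-Ab_{v}^{3}/3=m_{v},\qquad m_{v}\in[\delta\omega_{v}/2,\,2\delta\omega_{v}],
 \end{equation}
 and the $m_{v}$ are parameters. The new facets lie over the diamond $\{|p-v|_{1}\leq b_{v}\}$, which has area $2b_{v}^{2}\leq5\delta\omega_{v}$. Up to signs and a permutation, the normals at a new vertex are $(m,1)$, $(m+e_{1},1)$ and $(2m+e_{1}+e_{2},2)$. They form a basis, so the polytope is now Delzant.

 \item[(2)] \emph{Strips.} On the top and on the bottom, we blow up the four edges lying over $\{2\leq|x|\leq5,\ |y|=r\}$ with depth $\delta$. This is admissible, since at the neighboring vertices $\ell_{1}+\ell_{2}$ equals some $b_{v}$, which is of order $\sqrt\delta$. On $W$ minus the diamonds, the effect is to replace $U_{2}(y)$ by
 $$
  V(y)=\max\{0,\ |y|-r,\ (|y|-r+\delta)/2\}.
 $$

 \item[(3)] \emph{Marks.} We blow up the four top edges lying over the sides of $[-r,r]^{2}$, and their images under $(p,z)\mapsto(-p,-z)$ with the same depths. The depths are taken so small that the new facets lie over a subset of $\{|p|\leq2r\}$ of area at most $\delta^{2}$. We also require that the cones from the origin over the four new top facets have distinct volumes, smaller than those for all facets not created in this step.
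\end{enumerate}

We call a grid point \emph{free} if, up to sign, it is $(r,\frac{64}{39}+r)\in K_{0}$ or one of three chosen corners of the square around $o_{K_{1}}$, $o_{K_{+}}$ or $o_{K_{-}}$. At the other grid points we fix $m_{v}=\delta\omega_{v}$. The free diamonds do not meet the strips or the marks, and the depths in~(3) can be chosen independently of the free parameters in~\eqref{eq:mass}.

For small $\delta$, we thus obtain centrally symmetric Delzant polytopes $P$ of the form~\eqref{eq:form}, whose normal fan does not depend on the free parameters. The only purpose of the marks is the next statement.

\begin{lemma}\label{le:symmetry}
 The only linear maps preserving $P$ are $\pm\mathrm{Id}$.
\end{lemma}

\begin{proof}
 Such a map preserves volumes and hence each of the four pairs of marks. Its transpose has their normals $(\pm1,0,2)$, $(0,\pm1,2)$ as eigenvectors. Any three of these are linearly independent, so the map is scalar.
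\end{proof}

\subsection{Balancing the Cells}

Let $\Lambda=\sigma-A\,dp\,dz$, a signed measure on $P$, and let $\Lambda_{K}$ be its restriction to the part of $P$ over a set $K\subseteq\Delta$. Let $\rho$ be one half of the projection of $\Lambda$ to $\Delta$. On the top and the bottom, $d\sigma=w_{\pm}(p)\,dp$, where $w_{\pm}=1/2$ for the facets created in (1)--(3) and $w_{\pm}=1$ otherwise. Off the marks, $h_{\pm}=h$ and $w_{\pm}=w$ do not depend on the sign, and $\rho$ has density $w-Ah$ in the interior of $\Delta$. In addition, $\rho$ has a positive mass of order $\delta^{2}$ on $\partial\Delta$.

Let $E\subseteq\Delta$ be the union of the diamonds and the projections of the marks. Outside $E\cup W$, the density of $\rho$ is at least $\delta$. On $W\setminus E$, it equals
\begin{equation}\label{eq:rhostar}
 \rho_{*}(x,y)=\delta+\delta^{2}\big(U_{1}(x)+V(y)\big)-\tfrac12\1_{\{r-\delta\leq|y|\leq r+\delta\}}.
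\end{equation}
We now define $\theta$ by requiring that
\begin{equation}\label{eq:hangerMass}
 \int_{0}^{\theta(x)}\rho_{*}(x,y)\,dy=0,\qquad 2\leq x\leq5.
\end{equation}
As $\int_{0}^{\theta}V=\frac12(\theta-r)^{2}+\frac12\delta^{2}$ for $\theta\geq r+\delta$, this amounts to
\begin{equation}\label{eq:theta}
 1+\delta U_{1}(x)-\delta r=\frac{\gamma}{\theta}-\frac{\delta\theta}{2},\qquad\gamma:=1-\frac{\delta}{2}(r^{2}+\delta^{2}).
\end{equation}
On $[2,5]$, the left-hand side is affine with slope $2\delta$. The right-hand side is strictly decreasing and strictly convex in $\theta>0$. Hence $\theta$ is smooth, semialgebraic, strictly decreasing and \emph{strictly convex}, and $\theta\to1$ in $C^{1}$ as $\delta\to0$. From now on, the cells are formed with this function and the rectangle of Lemma~\ref{le:closing}.

\begin{proposition}\label{pr:balance}
 Fix a sufficiently small $\delta>0$. For $(s,t)$ near $(4,0)$, there are unique values of the free parameters, continuous in $(s,t)$, such that
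 \begin{equation}\label{eq:balance}
  \int_{K}(1,x,y)\,d\rho=\begin{cases}(0,0,0),&K=K_{0},K_{1},\\(0,0,\pm t),&K=K_{\pm}.\end{cases}
 \end{equation}
 The resulting polytope $P=P(s,t)$ satisfies $L_{P}(f)=\int f\,d\Lambda$, and $\int z\,d\Lambda_{K}=0$ for every cell $K$.
\end{proposition}

\begin{proof}
 The cut at $v$ changes the density of $\rho$ by $-\frac12+\frac{A}{2}(b_{v}-|p-v|_{1})$ on the diamond. This change is symmetric about $v$ and has total mass $-m_{v}$. Hence~\eqref{eq:balance} is a linear system for the free $m_{v}$. Its matrix is invertible and independent of $\delta,s,t$: each of $K_{1},K_{\pm}$ contains three affinely independent free points, while for $K_{0}$ the first moments vanish by symmetry and only the mass has to be adjusted.

 Consider first $s=4$ and $m_{v}=\delta\omega_{v}$ for all $v$. Then $\rho$ is the sum of $(\rho_{*}\1_{W}+\delta\1_{\Delta\setminus W})\,dp$, the changes just described, and an error of total variation $O(\delta^{3/2})$. Indeed, the overlaps of strips and diamonds contribute $O(\delta^{3/2})$, whereas the term $\delta^{2}U$, the boundary layer and the marks contribute $O(\delta^{2})$. By~\eqref{eq:hangerMass} and evenness in $y$, the density $\rho_{*}\1_{W}$ annihilates affine functions on each cell. In view of~\eqref{eq:weights}, the left-hand side of~\eqref{eq:balance} is therefore $o(\delta)$. Thus the solution for $(s,t)=(4,0)$ is $m_{v}=\delta(\omega_{v}+o(1))$, which is interior to the range in~\eqref{eq:mass}. The same then holds for nearby $(s,t)$.

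 All cells and bridges have $\rho$-mass zero, so $A=\sigma(\partial P)/|P|$, as required for $L_{P}(f)=\int f\,d\Lambda$. The last claim follows from central symmetry for $K_{0}$ and from the symmetry $z\mapsto-z$ over the other cells.
\end{proof}

\section{The Convex Order on the Components}\label{se:components}

In this section, $P=P(s,t)$ is the polytope of Proposition~\ref{pr:balance}. Consider the convex functions
$$
 f_{1}(x,y)=\max\{|y|,\Theta(x)\},\qquad f_{2}(x,y)=f_{1}(-x,-y),
$$
which we also regard as functions on $\R^{3}$. We shall prove the following.

\begin{theorem}\label{th:null}
 We have $L_{P}(f_{1})=4t$. If $t\geq0$, then $L_{P}\geq0$ on $\cC(P)$, and a function $f\in\cC(P)$ with $L_{P}(f)=0$ is affine in each of the following cases:
 \begin{enumerate}
  \item $t>0$;
  \item $t=0$ and $f$ is locally piecewise linear.
 \end{enumerate}
\end{theorem}

We begin by eliminating the variable $z$, using the one-dimensional case of an estimate of Zhou and Zhu~\cite{ZZ}. Let $f\in\cC(P)$ and write $\phi(p)=f(p,0)$ and $f_{\pm}(p)=f(p,\pm h_{\pm}(p))$. Apart from the vertical facets, $\int f\,d\Lambda$ is the integral over $\Delta$ of
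$$
 F(p)=w_{+}f_{+}+w_{-}f_{-}-A\int_{-h_{-}}^{h_{+}}f(p,z)\,dz.
$$
Bounding $f(p,\cdot)$ by its chords on $[-h_{-},0]$ and $[0,h_{+}]$ yields
\begin{equation}\label{eq:fiber}
 F\geq\Big(w_{+}-\frac{Ah_{+}}{2}\Big)f_{+}+\Big(w_{-}-\frac{Ah_{-}}{2}\Big)f_{-}-\frac{A(h_{+}+h_{-})}{2}\,\phi.
\end{equation}
The two brackets are positive because $w_{\pm}\geq1/2$ and $Ah_{\pm}<1$. Off the marks, we also have $f_{+}+f_{-}\geq2\phi$. Consequently,
\begin{equation}\label{eq:fiber2}
 F\geq2(w-Ah)\phi\quad\mbox{off }E,\qquad\mbox{and}\qquad F\geq-\phi\quad\mbox{if }f\geq0.
\end{equation}

The next lemma says that on each vertical section of $W$, the negative and positive parts of $\rho_{*}$ are in convex order and form an irreducible pair in the sense of~\cite{BNT}.

\begin{lemma}\label{le:hanger}
 Let $2\leq|x|\leq5$ and let $\psi$ be a continuous convex function on $J=[-\theta(|x|),\theta(|x|)]$. Then $\int_{J}\psi(y)\rho_{*}(x,y)\,dy\geq0$, with equality if and only if $\psi$ is affine.
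\end{lemma}

\begin{proof}
 The integral vanishes for affine functions, so we may assume that $\psi\geq\psi(0)=0$. Then $\psi(\pm y)\geq\psi(\pm2r)\,y/(2r)$ for $y\geq2r$, and hence $\psi(2r)+\psi(-2r)\leq\frac12\int_{J}\psi$. The two strips have width $2\delta$ and lie in $[-2r,2r]$. By~\eqref{eq:rhostar},
 $$
  \int_{J}\psi\rho_{*}\geq\delta\int_{J}\psi-\delta\big(\psi(2r)+\psi(-2r)\big)\geq\frac{\delta}{2}\int_{J}\psi.\qedhere
 $$
\end{proof}

Over a cell, $\Lambda$ similarly controls a convex function up to an affine one.

\begin{lemma}\label{le:cell}
 Let $K$ be a cell and let $f\in\cC(P)$ satisfy $f\geq f(o_{K},0)=0$. Then
 $$
  \int f\,d\Lambda_{K}\geq\delta\int_{K\setminus W}\phi.
 $$
 If the left-hand side is zero, then $\phi=0$ in the interior of $K$.
\end{lemma}

\begin{proof}
 Let $I=\int_{K\setminus W}\phi$, which is finite since $\phi\leq f_{+}+f_{-}$. The vertical facets contribute a nonnegative amount. The function $\rho_{*}\1_{W}+\delta\1_{\Delta\setminus W}$ is at most $1/2$ everywhere and at most $w-Ah$ off $E$. Hence~\eqref{eq:fiber2} gives
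 $$
  \frac12\int f\,d\Lambda_{K}\geq\int_{K\cap W}\rho_{*}\phi+\delta I-\int_{K\cap E}\phi.
 $$
 The first term on the right is nonnegative by Lemma~\ref{le:hanger}. The diamond at $v$ has area at most $5\delta\omega_{v}$ and the marks have area at most $\delta^{2}$, so~\eqref{eq:small} shows that $\int_{K\cap E}\phi\leq\delta I/4+\delta^{2}I\leq\delta I/2$. This proves the inequality. For the last claim, note that every interior point of $K$ lies on a vertical segment with endpoints in the interior of $K\setminus W$.
\end{proof}

It remains to see how the affine pieces fit together. This is where the curvature of the barriers is used.

\begin{lemma}\label{le:rigidity}
 Let $\phi$ be convex in the interior of $\Delta$, affine on every cell, and affine on every vertical section of $B$ and $-B$. Then $\phi-c_{1}f_{1}-c_{2}f_{2}$ is affine for some $c_{1},c_{2}\geq0$.
\end{lemma}

\begin{proof}
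 After subtracting an affine function, $\phi=\pm(c_{1}y+l(x))$ on $K_{\pm}$, with $l$ affine. Interpolating between the two barriers, we find that
 $$
  \phi(x,y)=c_{1}\theta(x)+y\,l(x)/\theta(x)\quad\mbox{on }B.
 $$
 Since $\phi_{yy}=0$, convexity forces $\phi_{xy}=0$, so $l/\theta$ is constant. As $\theta$ is not affine, $l=0$, and then $c_{1}\geq0$. Thus $\phi=c_{1}f_{1}$ on $K_{+}\cup K_{-}\cup B$. The identity extends to $K_{0}$ and $K_{1}$, because both sides are affine there and agree on two non-collinear boundary segments. As $f_{2}$ is affine on the union of these five sets, so is $\phi-c_{1}f_{1}-c_{2}f_{2}$, for any $c_{2}$. The same argument on the reflected union determines $c_{2}\geq0$, and the two unions overlap in $K_{0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:null}]
 The function $f_{1}$ equals $\pm y$ on $K_{\pm}$, is an affine function of $x$ on every other cell, and depends only on $x$ on the bridges. Hence $L_{P}(f_{1})=2\int f_{1}\,d\rho=4t$ by~\eqref{eq:hangerMass} and~\eqref{eq:balance}.

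 Let $t\geq0$ and $f\in\cC(P)$. For each cell $K$, choose an affine function $a_{K}$ supporting $f$ at $(o_{K},0)$. Proposition~\ref{pr:balance} and central symmetry give
 \begin{equation}\label{eq:decomp}
 \begin{split}
  L_{P}(f)={}&\sum_{K}\int(f-a_{K})\,d\Lambda_{K}+\int f\,d\Lambda_{B\cup(-B)}\\
  &+2t\,\partial_{y}(a_{K_{+}}-a_{K_{-}})+2t\,\partial_{y}(a_{-K_{-}}-a_{-K_{+}}).
 \end{split}
 \end{equation}
 The terms of the sum are nonnegative by Lemma~\ref{le:cell}. The next term is nonnegative by~\eqref{eq:fiber2} and Lemma~\ref{le:hanger}, as the bridges do not meet $E$. The last two terms are nonnegative by convexity, since $o_{K_{+}}-o_{K_{-}}=o_{-K_{-}}-o_{-K_{+}}$ is a positive multiple of $e_{2}$. Hence $L_{P}(f)\geq0$.

 Suppose that $L_{P}(f)=0$. Then all terms in~\eqref{eq:decomp} vanish, and the equality cases show that $\phi=f(\cdot,0)$ satisfies the hypotheses of Lemma~\ref{le:rigidity}. The second line of~\eqref{eq:decomp} equals $4t(c_{1}+c_{2})$, so $c_{1}=c_{2}=0$ in case~(i). The same holds in case~(ii) because $\theta$ is strictly convex. In both cases, $\phi$ is affine. Subtracting a supporting function at the origin, we may assume that $f\geq0$ and $\phi=0$. Now~\eqref{eq:fiber} shows that $f_{+}=f_{-}=0$ a.e., whence $f=0$.
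\end{proof}

\begin{remark}
 Let $t=0$ and consider any martingale transport from $A\,dp\,dz$ to $\sigma$. Since $L_{P}(f_{1}+f_{2})=0$, Jensen's inequality for $f_{1}+f_{2}$ is an equality at almost every starting point. Thus mass starting over a cell stays over that cell, and mass starting over a vertical section of a bridge stays over that section. In this sense the arcs $|y|=\theta(|x|)$, $3\leq|x|\leq s$, are barriers.
\end{remark}

\section{General Test Configurations}\label{se:testconf}

This section is independent of the construction above, and the dimension $n$ is arbitrary. By a reflection we mean a linear involution whose fixed space is a hyperplane.

\begin{proposition}\label{pr:polystable}
 Let $P\subseteq\R^{n}$ be a Delzant polytope with barycenter $0$ which is not preserved by any reflection. Suppose that $L_{P}\geq0$ on $\cC(P)$ and that every locally piecewise linear $f\in\cC(P)$ with $L_{P}(f)=0$ is affine. Then $(X,\alpha_{P})$ is K-polystable.
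\end{proposition}

For the proof, we need a one-sided Euler--Maclaurin formula without regularity assumptions. It follows by transporting the Lebesgue measure to the lattice with a martingale. Whenever $Q$ is a rational polytope, $k$ runs through the multiples of a fixed $k_{0}$ such that $k_{0}Q$ is a lattice polytope, and $m$ runs through $kQ\cap\Z^{n}$.

\begin{lemma}\label{le:EM}
 Let $g$ be continuous and concave on a rational Delzant polytope $Q$. Then
 $$
  \sum_{m}g(m/k)\leq k^{n}\int_{Q}g+\frac{k^{n-1}}{2}\int_{\partial Q}g\,d\sigma+o(k^{n-1}).
 $$
\end{lemma}

\begin{proof}
 Each $x\in kQ$ is the barycenter of a probability $\kappa_{x}$ on $kQ\cap\Z^{n}$ supported within a bounded distance of $x$. To see this, write $x=\sum a_{i}v_{i}$, where the $v_{i}$ are the vertices of $k_{0}Q$, $a_{i}\geq0$ and $\sum a_{i}=k/k_{0}$. Then $x$ is a convex combination of the points $\sum_{i}\lfloor a_{i}\rfloor v_{i}+lv_{j}$, where $l=\sum_{i}(a_{i}-\lfloor a_{i}\rfloor)$ is a bounded integer. We choose $\kappa_{x}$ measurably. When the unit lattice cube containing $x$ lies in $kQ$, we take the product distribution on its vertices.

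 The numbers $q_{m}=\int_{kQ}\kappa_{x}(\{m\})\,dx$ are bounded and equal to $1$ outside a bounded distance of $\partial(kQ)$. Thus the signed measures $\sigma_{k}=k^{1-n}\sum_{m}(1-q_{m})\delta_{m/k}$ have bounded total variation. Jensen's inequality gives $\sum q_{m}g(m/k)\leq k^{n}\int_{Q}g$; that is,
 $$
  \sum_{m}g(m/k)-k^{n}\int_{Q}g\leq k^{n-1}\int g\,d\sigma_{k}.
 $$
 For a polynomial in place of $g$, the two sides differ by $O(k^{n-2})$. The classical Euler--Maclaurin formula~\cite{GS}, which is the asserted expansion with equality for smooth functions, then shows that $\sigma_{k}\to\sigma/2$ on polynomials. By density, the convergence holds on all continuous functions.
\end{proof}

Let $\cY\to X\times\PP^{1}$ be an equivariant birational morphism from a projective manifold which is an isomorphism off the central fiber $\cY_{0}$. Let $\pi:\cY\to X$ be the projection and $\zeta$ the coordinate on $\PP^{1}$. Consider an ample class
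$$
 \cB=\pi^{*}\alpha_{Q}+D,\qquad\cY_{0}\leq D\leq C\cY_{0},
$$
where $Q$ is a rational Delzant polytope for $X$ and $D$ is a rational divisor. We take $k_{0}$ such that $k_{0}D$ is integral. The space $R_{k}=H^{0}(X,k\alpha_{Q})$ has a basis of monomials indexed by $m\in kQ\cap\Z^{n}$. For $\lambda\in\Z$, let $\cF^{\lambda}R_{k}$ consist of those $u\in R_{k}$ for which $\zeta^{-\lambda}\pi^{*}u$ has poles bounded by $kD$ along $\cY_{0}$. This filtration is multiplicative, its jumps lie in $[k,Ck]$, and
\begin{equation}\label{eq:sections}
 H^{0}(\cY,k\cB)=\bigoplus_{\lambda\geq0}\zeta^{-\lambda}\cF^{\lambda}R_{k}.
\end{equation}

Given $\eta\in\Z^{n}$, order the exponents $m$ by $\langle\eta,m\rangle$, breaking ties lexicographically. The leading exponent of a section is the smallest one that occurs in it. Let $\lambda^{\eta}_{k}(m)$ be the largest $\lambda$ such that some element of $\cF^{\lambda}R_{k}$ has leading exponent $m$. The dimension of a subspace is the number of its leading exponents. Hence, if $R_{k}(\eta,b)$ is the span of the monomials with $\langle\eta,m\rangle\geq b$, then
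\begin{equation}\label{eq:count}
 \dim\big(\cF^{\lambda}R_{k}\cap R_{k}(\eta,b)\big)\leq\#\{m:\,\lambda_{k}^{\eta'}(m)\geq\lambda,\ \langle\eta,m\rangle\geq b\}
\end{equation}
for all $\eta'\in\Z^{n}$, with equality if $\eta'=\eta$ or $b=-\infty$.

The function $g$ in the next lemma is the concave transform of~\cite{BC,WN}. Part~(i) is known from these works; we include the short proof in our setting.

\begin{lemma}\label{le:DFbound}
 Fix $\eta$ and write $\lambda_{k}=\lambda_{k}^{\eta}$. There is a continuous concave function $g:Q\to[1,C]$ with the following properties.
 \begin{enumerate}
  \item We have $\lambda_{k}(m)/k\leq g(m/k)$, and the difference tends to zero uniformly for $m/k$ in compact subsets of the interior of $Q$.
  \item For $1\leq i\leq n$,
  $$
   |Q|\DF(\cY,\cB)\geq L_{Q}(-g)+\int_{Q}\dist(\partial_{i}g,\Z).
  $$
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) The function $(k,m)\mapsto\lambda_{k}(m)$ is superadditive. Hence $x\mapsto\sup_{k}\lambda_{k}(kx)/k$, where $kx$ is required to be integral, is bounded and concave on the rational points of $Q$. It determines a concave function $g$ in the interior. Since $Q$ is a polytope, $g$ extends continuously to $Q$ by~\cite{GKR}, and by concavity the extension dominates the original boundary values. This gives the inequality.

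 Let $x$ be a rational interior point and $\eps>0$, and choose $k_{1}$ with $\lambda_{k_{1}}(k_{1}x)\geq k_{1}(g(x)-\eps)$. For large $k$, write $k=lk_{1}+k'$ with $\eps k\leq k'\leq2\eps k$. If $|m/k-x|<\eps\dist(x,\partial Q)$, then $m-lk_{1}x\in k'Q$, and superadditivity yields $\lambda_{k}(m)\geq(1-2\eps)k(g(x)-\eps)$. A finite covering completes the argument.

 (ii) Let $A_{Q}=\sigma(\partial Q)/|Q|$. By~\eqref{eq:sections}, we have $h^{0}(\cY,k\cB)=\sum_{m}(\lambda_{k}(m)+1)$. Riemann--Roch then gives $\sum_{m}\lambda_{k}(m)=\beta_{0}k^{n+1}+\beta_{1}k^{n}+O(k^{n-1})$, where
 $$
  \beta_{0}=\frac{\cB^{n+1}}{(n+1)!},\qquad\beta_{1}=-\frac{K_{\cY/\PP^{1}}\cdot\cB^{n}}{2\,n!}.
 $$
 Thus $|Q|\DF(\cY,\cB)=A_{Q}\beta_{0}-2\beta_{1}$, and $\beta_{0}=\int_{Q}g$ by~(i). Set $d_{k}(m)=kg(m/k)-\lambda_{k}(m)\geq0$. Lemma~\ref{le:EM} shows that
 $$
  \limsup_{k}\frac{2}{k^{n}}\sum_{m}d_{k}(m)\leq\int_{\partial Q}g\,d\sigma-2\beta_{1}=|Q|\DF(\cY,\cB)-L_{Q}(-g).
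 $$
 On the other hand, as $\lambda_{k}$ is integer-valued,
 $$
  \dist\Big(kg\big(\tfrac{m+e_{i}}{k}\big)-kg\big(\tfrac{m}{k}\big),\Z\Big)\leq d_{k}(m)+d_{k}(m+e_{i})
 $$
 whenever $m,m+e_{i}\in kQ$. For $m=\lfloor kx\rfloor$, the left-hand side tends to $\dist(\partial_{i}g(x),\Z)$ at every interior point $x$ where $g$ is differentiable. Sum over $m$ and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:polystable}]
 Let $(\cX,\cA)$ be a K\"ahler test configuration. It has an equivariant K\"ahler resolution $\cY$ which dominates $X\times\PP^{1}$ and agrees with it off the central fiber; cf.~\cite{DR,SD18}. The space $H^{2}(\cY,\R)$ is spanned by $\pi^{*}H^{2}(X,\R)$ and the components of $\cY_{0}$, hence by divisors. Therefore $\cY$ is projective, and $\cA$ pulls back to a nef class $\pi^{*}\alpha_{P}+D$ with a real divisor $D$ supported on $\cY_{0}$. Adding a multiple of the fiber, we may assume that $D\geq2\cY_{0}$.

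 (i) We first prove semistability. Choose ample classes $\cB_{j}=\pi^{*}\alpha_{P_{j}}+D_{j}$ with rational $P_{j}\to P$ and $D_{j}\to D$. By~\eqref{eq:DF}, their Donaldson--Futaki invariants converge to $\DF(\cX,\cA)$. Let $g_{j}^{\eta}$ be the associated concave transforms; they are uniformly bounded. We apply Lemma~\ref{le:compact} to $-g_{j}^{\eta}$ minus a supporting affine function at the origin. After passing to a diagonal subsequence, $g_{j}^{\eta}$ converges to a concave function $g^{\eta}\geq1$ for every $\eta\in\Z^{n}$. The gradients converge a.e., so Lemmas~\ref{le:compact} and~\ref{le:DFbound} yield
 $$
  |P|\DF(\cX,\cA)\geq L_{P}(-g^{\eta})+\int_{P}\dist(\partial_{i}g^{\eta},\Z)\geq0.
 $$

 Assume from now on that $\DF(\cX,\cA)=0$. Then $L_{P}(-g^{\eta})=0$ and $\nabla g^{\eta}\in\Z^{n}$ a.e. As the gradient is locally bounded, $-g^{\eta}$ is locally piecewise linear, and hence affine by hypothesis.

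 (ii) Next, we show that $g^{\eta}$ does not depend on $\eta$. We identify vectors with linear functions and regard them as random variables under the uniform distribution on $P$. Letting $k\to\infty$ and then $j\to\infty$ in~\eqref{eq:count}, we see that all $g^{\eta}$ have the same law and that
 \begin{equation}\label{eq:domination}
  |\{g^{\eta}\geq a,\ \eta\geq b\}|\leq|\{g^{\eta'}\geq a,\ \eta\geq b\}|,\qquad a,b\in\R,\quad\eta,\eta'\in\Z^{n}.
 \end{equation}
 Here we have used that such inequalities between joint distribution functions are preserved under weak convergence. In particular, $g^{\eta}=\xi^{\eta}+c$ with a common constant $c$, and the vectors $\xi^{\eta}\in\Z^{n}$ have the same norm in $L^{2}(P)$. Thus they form a finite set $\Xi$.

 By scaling and approximation, \eqref{eq:domination} shows that for every $\eta\in\R^{n}$ there is $\xi_{*}\in\Xi$ with
 $$
  |\{\xi_{*}\geq a,\ \eta\geq b\}|\leq|\{\xi\geq a,\ \eta\geq b\}|,\qquad a,b\in\R,\quad\xi\in\Xi.
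 $$
 By Hoeffding's covariance identity, the difference of the two sides integrates over $(a,b)$ to $\int_{P}(\xi-\xi_{*})\eta$. Therefore, if $\xi$ minimizes $\int_{P}\xi\eta$ over $\Xi$, then $(\xi,\eta)$ has the same law as $(\xi_{*},\eta)$.

 Suppose that $\Xi$ is not a singleton. Let $[\xi,\xi']$ be an edge of its convex hull and let $\Pi$ be the hyperplane orthogonal to $\xi-\xi'$ in $L^{2}(P)$. For $\eta$ in a nonempty open subset of $\Pi$, both $\xi$ and $\xi'$ are minimizers, so that
 $$
  \int_{P}e^{a\xi+\eta}=\int_{P}e^{a\xi'+\eta},\qquad a\in\R.
 $$
 By analyticity, this holds for all $\eta\in\Pi$. As $\xi$ and $\xi'$ have equal norms, they lie outside $\Pi$ and are exchanged by the orthogonal reflection in $\Pi$. This reflection thus preserves the Laplace transform of $\1_{P}$, and its transpose preserves $P$, contrary to the hypothesis. We conclude that all $g^{\eta}$ equal one function $g=\xi+c$, with $\xi\in\Z^{n}$.

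 (iii) It remains to identify $\cX$. The Delzant polytope $\{(x,\lambda):x\in P,\ 0\leq\lambda\leq g(x)\}$ defines the product test configuration $(\cX',\cA')$ associated with $\xi$. We replace $\cY$ by a model which also dominates $\cX'$; pulling back the $\cB_{j}$ does not change their filtrations. On $\cY$, write $\cA'=\pi^{*}\alpha_{P}+D'$. For rational $c_{j}\to c$, the same construction with $P_{j}$ and $\xi+c_{j}$ gives divisors $D_{j}'\to D'$, whose filtrations are $R_{k}(\xi,\lambda-kc_{j})$.

 Let $D_{j}\wedge D_{j}'$ be the coefficientwise minimum. Its filtration is the intersection of the two filtrations. Hence~\eqref{eq:sections}, which does not require ampleness, and the equality case of~\eqref{eq:count} show that
 $$
  \vol(\pi^{*}\alpha_{P_{j}}+D_{j}\wedge D_{j}')=(n+1)!\int_{P_{j}}\min\{g_{j}^{\xi},\,\xi+c_{j}\}.
 $$
 As the volume is continuous, we obtain
 $$
  \vol(\pi^{*}\alpha_{P}+D\wedge D')=(n+1)!\int_{P}g=\vol(\pi^{*}\alpha_{P}+D)=\vol(\pi^{*}\alpha_{P}+D').
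 $$
 By~\cite[Theorem~A]{FKL}, subtracting a nonzero effective real divisor from a nef and big real divisor on a projective manifold strictly decreases the volume. It follows that $D=D\wedge D'=D'$.

 Since $\cA$ and $\cA'$ are K\"ahler and have the same pullback, the maps $\cY\to\cX$ and $\cY\to\cX'$ contract the same curves. Their fibers are connected and projective, so they have the same fibers. As both targets are normal, $\cX$ is equivariantly isomorphic to $\cX'$.
\end{proof}

\section{Main Results}\label{se:main}

\subsection{The Transcendental Conjecture}

The polytopes $P(s,t)$ of Proposition~\ref{pr:balance} have a common normal fan. They define one smooth projective toric threefold $X$ and a continuous family of K\"ahler classes $\alpha(s,t)$ on it, for $(s,t)$ near $(4,0)$. By central symmetry, all these classes have vanishing Futaki invariant.

\begin{theorem}\label{th:main}
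 The classes $\alpha(s,t)$ have the following properties.
 \begin{enumerate}
  \item If $t>0$, then $\alpha(s,t)$ is K-polystable and contains a cscK metric.
  \item If $t=0$, then $\alpha(s,t)$ is K-polystable but contains no cscK metric. Moreover, $L_{P(s,0)}(f)>0$ for every non-affine convex piecewise linear function $f$ with real coefficients.
  \item If $t<0$, then $\alpha(s,t)$ is not K-semistable.
 \end{enumerate}
 In particular, the equivalence~\eqref{eq:YTD} is false.
\end{theorem}

\begin{proof}
 Write $P=P(s,t)$. For $t\geq0$, Theorem~\ref{th:null} and Lemma~\ref{le:symmetry} verify the hypotheses of Proposition~\ref{pr:polystable}, so $\alpha(s,t)$ is K-polystable.

 (i) If the inequality of Proposition~\ref{pr:criterion} failed for every $\eps>0$, Lemma~\ref{le:compact} would produce a non-affine $f\in\cC(P)$ with $L_{P}(f)\leq0$. This is excluded by Theorem~\ref{th:null}.

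 (ii) The function $f_{1}$ is continuous, convex and not affine, and $L_{P}(f_{1})=0$. After normalization, it violates the inequality of Proposition~\ref{pr:criterion}. The second assertion is contained in Theorem~\ref{th:null}.

 (iii) We have $L_{P}(f_{1})<0$. By uniform approximation and scaling, $L_{P}(f)<0$ for a convex piecewise linear $f$ with integral slopes. For large $C$, the polytope $\{(x,\lambda):x\in P,\ 0\leq\lambda\leq C-f(x)\}$ defines a toric test configuration with $\DF=L_{P}(f)/|P|$; cf.~\cite{Apostolov,Don02}.
\end{proof}

\begin{remark}
 (i) As the Futaki invariant vanishes, $\alpha(s,0)$ contains no extremal metric either. Thus~\eqref{eq:YTD} also fails in its equivariant and relative forms.

 (ii) The second assertion of Theorem~\ref{th:main}\,(ii) shows that admitting toric degenerations with irrational slopes does not restore the equivalence. For this assertion, dimension three is the lowest possible. Indeed, by Donaldson's results~\cite{Don02,Don09}, a semistable polygon without a cscK metric admits a function with a single straight crease on which $L_{P}$ vanishes.

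 (iii) We do not claim that any of the classes $\alpha(s,0)$ is rational, and our construction does not address manifolds with a discrete automorphism group.
\end{remark}

\subsection{The Shape of the Wall}

The invariant~\eqref{eq:DF} of a fixed degeneration is a rational function of the class. One might therefore expect stability to be described by polynomial inequalities on the K\"ahler cone. The curved barriers rule this out.

\begin{corollary}\label{co:semialg}
 Neither the set of K\"ahler classes containing a cscK metric nor the set of K-semistable K\"ahler classes is a semialgebraic subset of $H^{1,1}(X,\R)$.
\end{corollary}

\begin{proof}
 Set
 $$
  T(s)=\int_{3}^{s}\int_{0}^{\theta(x)}y\,\rho_{*}(x,y)\,dy\,dx,\qquad\tau=t+T(s).
 $$
 By~\eqref{eq:hangerMass}, the equations~\eqref{eq:balance} for $K_{\pm}$ are equivalent to
 $$
  \int_{K_{\pm}\cup(B\cap\{\pm y\geq0\})}(1,x,y)\,d\rho=(0,0,\pm\tau).
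 $$
 These two domains, like $K_{0}$ and $K_{1}$, are polygons whose vertices are semialgebraic functions of $s$. The densities of $\rho$ in $\Delta$ and on $\partial\Delta$ are piecewise affine. Hence the $m_{v}$, the $b_{v}$ and finally the class are semialgebraic functions of $(s,\tau)$ on a small rectangle around $(4,T(4))$. By Theorem~\ref{th:main}, the preimages of the two sets in question are $\{\tau>T(s)\}$ and $\{\tau\geq T(s)\}$. It therefore suffices to show that $T$ is not semialgebraic on any interval.

 From~\eqref{eq:rhostar} and~\eqref{eq:theta}, we compute that
 $$
  \int_{0}^{\theta}y\,\rho_{*}\,dy=\frac{\delta\gamma}{2}\,\theta+\frac{\delta^{2}}{12}\,\theta^{3}+\mathrm{const},\qquad dx=-\frac{1}{2\delta}\Big(\frac{\gamma}{\theta^{2}}+\frac{\delta}{2}\Big)\,d\theta.
 $$
 Consequently,
 $$
  T(s)=-\frac{\gamma^{2}}{4}\log\theta(s)+G(\theta(s))
 $$
 with a Laurent polynomial $G$. The claim follows because $\theta$ is semialgebraic and strictly monotone, whereas the logarithm is not semialgebraic on any interval.
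\end{proof}

Our last result concerns line bundles and algebraic test configurations. Recall that the components of the central fiber of a toric test configuration correspond to the affine pieces of its convex function.

\begin{corollary}\label{co:complexity}
 For every $N$, there is an ample line bundle on $X$ with vanishing Futaki invariant which is destabilized by a toric test configuration, although its polytope $Q$ satisfies $L_{Q}(f)>0$ for every non-affine maximum $f$ of at most $N$ affine functions.
\end{corollary}

\begin{proof}
 Let $P=P(4,0)$. Approximating $P(4,t)$ for $t\uparrow0$, we find centrally symmetric rational polytopes $Q_{j}\to P$ with $L_{Q_{j}}(f_{1})<0$. A multiple of $Q_{j}$ defines an ample line bundle with vanishing Futaki invariant, and it is destabilized by a rational piecewise linear approximation of $f_{1}$.

 Suppose that for infinitely many $j$, there is a non-affine maximum $u_{j}$ of $N$ affine functions with $L_{Q_{j}}(u_{j})\leq0$. We may assume that $u_{j}$ is normalized and $\int_{\partial Q_{j}}u_{j}\,d\sigma=1$. Lemma~\ref{le:compact} yields a non-affine limit $u\in\cC(P)$ with $L_{P}(u)\leq0$. Each of the $N$ sequences of affine functions is locally bounded above in the interior of $P$. Along a subsequence, it therefore either converges or tends to $-\infty$ there. Hence $u$ is a maximum of at most $N$ affine functions, contradicting Theorem~\ref{th:main}\,(ii).
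\end{proof}

\end{document}
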